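\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsfonts, amsthm}
\usepackage{enumerate}

\title{Unions of surfaces in $\mathbb{R}^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\hdim}{\mathop{\mathrm{hdim}}}
\newcommand{\dist}{\mathop{\mathrm{dist}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\LL}{\mathbf{L}}
\newcommand{\Ss}{\mathbf{S}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\begin{abstract}
We bound from below the Hausdorff dimension of the union of an arbitrary Borel subcollection of a smooth finite-type family of surfaces in $\R^n$. The bound depends only on the dimension of the subcollection and on a linear-algebraic invariant of the family. It is sharp for spheres of every dimension and codimension, and for every finite-dimensional space of polynomial maps that is invariant under translations and dilations. For such spaces, subspaces are the only obstruction to a restricted projection theorem. We also obtain the sharp lower bound for the dimension of the set of $k'$-planes contained in a collection of $k$-planes.
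\end{abstract}
\maketitle

\section{Introduction}

How small can the union of a collection of surfaces in $\R^n$ be, if nothing is known about the collection except its Hausdorff dimension? For lines and planes the answer is known.

\begin{theorem}[Zahl \cite{Zlines} for $k=1$, Gan \cite{Gan} in general] \label{known}
Let $0<k\le d<n$ be integers and $0\le\beta\le1$. If $\LL$ is a nonempty Borel collection of $k$-planes in $\R^n$ with $\hdim\LL\ge(k+1)(d-k)+\beta$, then its union has dimension at least $d+\beta$.
\end{theorem}

The case $k=1$ was conjectured by D.~Oberlin, and the case $d=k$ is in \cite{HKM}. The finite-field version of Theorem \ref{known} was proved first, by R.~Oberlin \cite{RO}. For unions of geodesics see \cite{Li}.

Curved surfaces present a further difficulty, since two of them can be tangent. Sharp results are known for circles in the plane \cite{Wcirc,KOV}, for more general plane curves \cite{PYZ,Zcurves}, and for projections onto the osculating spaces of a nondegenerate curve \cite{GGW}. Here we allow tangency of any finite order together with arbitrary dimension and codimension.

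Let $\WW\subset\R^N$ and $\TT\subset\R^k$ be open, and let $\Phi:\WW\times\TT\to\R^m$ be smooth. Write $\Phi_t(w)=\Phi(w,t)$. Each $w$ determines a surface
\[
\Gamma_w=\{(t,\Phi_t(w)):t\in\TT\}\subset\R^{k+m}.
\]
Let $\HH_j$ be the space of homogeneous polynomial maps $\R^k\to\R^m$ of degree $j$. Let $\Phi^j_t(w)\in\HH_j$ be the term of degree $j$ in the Taylor series of $s\mapsto\Phi(w,t+s)$, and put $J^j_t=(\Phi^0_t,\dots,\Phi^j_t)$. We say that $\Phi$ has \emph{type} $q\ge1$ if $J^q_t$ is an immersion for every $t$ and if, for each $j\le q$, the rank of $DJ^j_t(w)$ does not depend on $(w,t)$. The \emph{symbols} of the family are the spaces
\[
\g_j=\g_j(w,t)=D\Phi^j_t(w)\bigl(\ker DJ^{j-1}_t(w)\bigr)\subset\HH_j,\qquad 1\le j\le q.
\]
They record the ways in which two nearby surfaces can separate after agreeing to order $j-1$. For a subspace $G\subset\R^m$, let $\g_j(G)$ consist of the elements of $\g_j$ with values in $G$. Set
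\[
\kappa(r)=\max_{w,t}\ \max_{\dim G=r}\ \sum_{j=1}^q\dim\g_j(G).
\]

\begin{theorem} \label{main}
Suppose that $\Phi$ has type $q$, that $0\le r<m$ is an integer, and that $A\subset\WW$ is a nonempty Borel set. Then for almost every $t\in\TT$,
\begin{equation} \label{slicebound}
\hdim\Phi_t(A)\ge\min\bigl(r+1,\ \hdim A-\kappa(r)\bigr).
\end{equation}
Consequently,
\begin{equation} \label{unionbound}
\hdim\bigcup_{w\in A}\Gamma_w\ge k+\min\bigl(r+1,\ \hdim A-\kappa(r)\bigr).
\end{equation}
\end{theorem}

Inequality \eqref{slicebound} is a restricted projection theorem in the sense of \cite{FO}. For a large class of linear families it is the exact answer.

\begin{theorem} \label{polythm}
Let $V$ be a finite-dimensional space of polynomial maps $\R^k\to\R^m$ that is invariant under translations and dilations of $\R^k$, and let $\pi_t(P)=P(t)$. For integers $0\le i\le\dim V$, put
\[
f(i)=\min_{U\subset V,\ \dim U=i}\ \max_t\ \dim\pi_t(U),
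\]
where $U$ runs over subspaces, and extend $f$ linearly between integers. Then for every nonempty Borel set $A\subset V$,
\[
\hdim\pi_t(A)\ge f(\hdim A)\qquad\text{for almost every }t.
\]
For each value of $\hdim A$ there is a set for which equality holds.
\end{theorem}

The proof identifies $f$. Let $D(r)$ be the largest dimension of a space $V_G=\{P\in V:P(\R^k)\subset G\}$, where $G$ is an $r$-dimensional subspace of $\pi_0(V)$. Then $f$ rises from $r$ to $r+1$ on $[D(r),D(r)+1]$, and is constant from there to $D(r+1)$. Here are three examples.
\begin{enumerate}[(i)]
\item For all maps of degree at most $q$, we have $D(r)=r\binom{k+q}{k}$. Thus a collection of polynomial graphs of dimension $r\binom{k+q}{k}+\beta$, with $0\le\beta\le1$, has a union of dimension at least $k+r+\beta$.
\item Take any finite-dimensional representation of $SL_2(\R)$, and project onto the span of the highest weight vectors after applying a unipotent element. This is the case $k=1$, $V=\bigoplus_i\{\deg P\le q_i\}$, and $D(r)$ is the sum of the $r$ largest dimensions of irreducible constituents. Projection theorems of this kind are used in effective equidistribution; see \cite{LMW,Ohm}.
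\item For the restriction of forms $F(x_0,x)$ of a fixed degree to the hyperplanes $x_0=t\cdot x$, the integers $f(i)$ are those of Green's hyperplane restriction theorem \cite{Green}. That theorem therefore holds for arbitrary Borel sets of forms.
\end{enumerate}

Theorem \ref{main} is also sharp for some nonlinear families.

\begin{theorem} \label{spherethm}
Let $0<k\le d<n$ be integers and $0\le\beta\le1$. If $\Ss$ is a nonempty Borel collection of $k$-spheres in $\R^n$ with $\hdim\Ss\ge(k+2)(d-k)+\beta$, then its union has dimension at least $d+\beta$.
\end{theorem}

To see that this cannot be improved when $d>k$, take all spheres lying in a $\beta$-dimensional family of parallel $d$-planes. When $d=k$, take concentric spheres in one $(k+1)$-plane.

Finally, we obtain the Euclidean form of the most general result of \cite{RO}. It is an analogue of the Kruskal--Katona theorem for Hausdorff dimension, and its case $k'=0$ is Theorem \ref{known}.

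\begin{theorem} \label{shadowthm}
Let $0\le k'<k\le d<n$ be integers and $0\le\beta\le k'+1$. If $\LL$ is a nonempty Borel collection of $k$-planes in $\R^n$ with $\hdim\LL\ge(k+1)(d-k)+\beta$, then the set of $k'$-planes contained in members of $\LL$ has dimension at least $(k'+1)(d-k')+\beta$.
\end{theorem}

This is sharp by the example of all $k$-planes in a $\beta$-dimensional family of $d$-planes inside a $(d+1)$-plane.

Theorem \ref{main} sees only the symbols, and it is not sharp for every family. For the map $P\mapsto(P(t),P'(t))$ on quadratic polynomials, for instance, it gives less than \cite{GGGHMW,GGW}.

Our main tool is an infinitesimal form of Wolff's hairbrush \cite{W95}, whose iteration is the method of \cite{RO}. We combine it with the multilinear Kakeya inequality \cite{BCT}. The use of that inequality for this problem, through a broad--narrow dichotomy as in \cite{BG}, is due to Zahl \cite{Zlines}. Adding up entropy over many short ranges of scales follows Hochman and Shmerkin \cite{HS}. We use neither decoupling nor the recently announced solution of the local smoothing and Kakeya conjectures \cite{OAI}.

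Section \ref{prelim} collects definitions and lemmas. Theorem \ref{main} is proved in Section \ref{surfaces}, and Theorems \ref{polythm}, \ref{spherethm} and \ref{shadowthm} in Section \ref{apps}.

\section{Preliminaries} \label{prelim}

The idea of the proof is as follows. If \eqref{slicebound} fails, there is a scale at which the slices $\Phi_t(A)$ are too small and also grow at a rate below $r+1$. Because they are small, many surfaces pass through a typical point. We show that these surfaces separate from one another in at least $r+1$ independent directions.

Now fix one surface, and consider the hairbrush of surfaces that touch it and separate like a given homogeneous polynomial $v$. A hair attached at $t'$ is displaced by $v(t-t')$ in the slice at $t$. As $t'$ moves along a line, these displacements fill out a segment in that slice. So a typical point of the slice lies on $r+1$ transversal segments. By the multilinear Kakeya inequality the slice grows at rate $r+1$, which is a contradiction.

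Throughout this section and the next, we fix $r$ and a point $(w_0,t_0)$, and write $p=r+1$, $\kappa=\kappa(r)$ and $\g_j=\g_j(w_0,t_0)$. Logarithms are to base $2$. For a pair $w,w'$ and a point $t$, we abbreviate
\[
\Delta_j=\Phi^j_t(w)-\Phi^j_t(w').
\]

\begin{lemma} \label{local}
For every $\eta>0$ there are a ball $W$ centered at $w_0$ and a cube $T$ centered at $t_0$ such that, for $w,w'\in W$ and $t,t+s\in T$:
\begin{enumerate}[(a)]
\item $|w-w'|\lesssim\max_{0\le j\le q}|\Delta_j|\le1$;
\item $\Phi_{t+s}(w)-\Phi_{t+s}(w')=\sum_{j=0}^q\Delta_j(s)+O(|w-w'||s|^{q+1})$;
\item $\dist(\Delta_j,\g_j)\le\frac\eta2|\Delta_j|+O(\max_{i<j}|\Delta_i|)$ for $1\le j\le q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) holds because $J^q_{t_0}$ is an immersion, and (b) is Taylor's theorem.

For (c), let $B=DJ^j_{t_0}(w_0)$ and $Y=(\ker B)^\perp$. The map $(w,t)\mapsto(J^j_t(w),t)$ has constant rank, so it has the same local image as its restriction to $w\in w_0+Y$. On that affine subspace, and near $(w_0,t_0)$, the derivative of $J^j_t$ is close to the injective map $B|_Y$. Hence the distance from $\Delta=(\Delta_0,\dots,\Delta_j)$ to the range of $B$ is $o(|\Delta|)$ as the neighborhood shrinks. Every vector $(e_0,\dots,e_j)$ in the range of $B$ satisfies $\dist(e_j,\g_j)\lesssim\max_{i<j}|e_i|$, by the definition of $\g_j$. This gives (c).
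\end{proof}

Let $\Sigma=\{1\}\times\{0,\dots,q\}^{k-1}\subset\Z^k$. A homogeneous polynomial of degree at most $q$ that vanishes on $\Sigma$ is zero.

\begin{lemma} \label{compact}
For every $\rho>0$ there is $\eta>0$ with the following property. For $1\le j\le q$, let $\VV_j\subset\HH_j$ be a set of unit vectors within distance $\eta$ of $\g_j$. Suppose that
\[
|v_1(\sigma_1)\wedge\dots\wedge v_p(\sigma_p)|<\eta\qquad\text{for all }v_i\in\textstyle\bigcup_j\VV_j,\ \sigma_i\in\Sigma.
\]
Then there are subspaces $U_j\subset\HH_j$ with $\sum_j\dim U_j\le\kappa$ such that each $\VV_j$ lies within distance $2^{-\rho}$ of $U_j$.
\end{lemma}

\begin{proof}
Otherwise, take counterexamples with $\eta\to0$. After passing to a subsequence, for each $j$ the sets $\VV_j$ are either all empty or converge in the Hausdorff metric to a subset of $\g_j$. The values on $\Sigma$ of the limiting polynomials lie in an $r$-dimensional subspace $G$, and hence so do all their values. Then $U_j=\g_j(G)$ works far enough along the sequence.
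\end{proof}

We now make precise what it means for two surfaces to separate like a single homogeneous polynomial. Let $L$ be a positive integer and $I$ an interval. The pair $(w,w')$ has \emph{contact of order $j$ at $t$ on $I$}, where $1\le j\le q$, if $\Delta_j\ne0$ and the following holds. For every $z\in I$, the number $a$ defined by $|\Delta_j|2^{-ja}=2^{-z}$ satisfies
\begin{equation} \label{contact}
a\ge L\qquad\text{and}\qquad|\Delta_i|2^{-ia}\le2^{-z-L}\quad\text{for }0\le i\le q,\ i\ne j.
\end{equation}
We call $v=\Delta_j/|\Delta_j|$ the \emph{shape} of the contact.

Condition \eqref{contact} implies $|\Delta_i|\le2^{-L}|\Delta_j|$ for $i<j$. So if $L$ is large, Lemma \ref{local}(c) shows that the shape is within $\eta$ of $\g_j$. Parts (a) and (b) of that lemma give
\begin{equation} \label{hair}
\Phi_{t+s}(w)-\Phi_{t+s}(w')=\Delta_j(s)+O(2^{-z-L})\qquad\text{when }|s|\lesssim2^{-a}.
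\end{equation}
Indeed, the Taylor remainder is $O(2^{-a}\max_i|\Delta_i|2^{-ia})=O(2^{-a-z})$.

A \emph{star at $t$ on $I$} consists of a center $w$ and partners $w_1,\dots,w_p$, not necessarily distinct, together with $\sigma_1,\dots,\sigma_p\in\Sigma$. We require that each pair $(w,w_i)$ have contact at $t$ on $I$, of some order $j_i$ and shape $v_i$, and that
\[
|v_1(\sigma_1)\wedge\dots\wedge v_p(\sigma_p)|\ge\eta.
\]

We end with two facts about Shannon entropy $H$. All random variables take finitely many values. We write $I(\cdot\,;\cdot)$ for mutual information, and $[Z]_z$ for the dyadic cube of side $2^{-z}$ containing a point $Z$.

We use the multilinear Kakeya inequality \cite{BCT} (see \cite{Guth} for a short proof) in the following form. Let $p\ge2$, and for $1\le i\le p$ let $f_i$ be a convex combination of indicator functions of $\delta$-tubes in $\R^p$ whose directions are within a small constant $c_p$ of the $i$th coordinate axis. Then for every $\epsilon>0$,
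\begin{equation} \label{mlk}
\int_{[-1,1]^p}\prod_{i=1}^pf_i^{1/(p-1)}\lesssim_\epsilon\delta^{p-\epsilon}.
\end{equation}

\begin{lemma} \label{entkakeya}
For every $\eta'>0$ there is $c>0$ such that the following holds. Let $u_1,\dots,u_p\in\R^m$ be unit vectors with $|u_1\wedge\dots\wedge u_p|\ge\eta'$. Let $Z$ be a random point of $[0,1]^m$. Let $\ell_1,\dots,\ell_p$ be random lines passing within $O(2^{-L})$ of $Z$, with the direction of $\ell_i$ within $c$ of $u_i$. Then, uniformly as $L\to\infty$,
\[
H([Z]_L)\ge\sum_{i=1}^pH([Z]_L\mid\ell_i)-o(L).
\]
\end{lemma}

\begin{proof}
The case $p=1$ is trivial. For $p\ge2$, take a linear map $\Pi:\R^m\to\R^p$ of norm $O(1/\eta')$ that sends the $u_i$ to the standard basis, and put $Y=[\Pi Z]_L$. If $c$ is small, $\Pi$ is bi-Lipschitz on each $\ell_i$. So it suffices to prove the inequality with $Y$ in place of $[Z]_L$.

Let $f_i(y)$ be the probability that the $O(2^{-L})$-neighborhood of $\Pi\ell_i$ contains the cube $y$. Given $Y=y$, the line $\ell_i$ lies in a set of probability $f_i(y)$. Hence $I(Y;\ell_i)\ge-\E\log f_i(Y)$. By Jensen's inequality and \eqref{mlk},
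\[
H(Y)+\frac1{p-1}\sum_i\E\log f_i(Y)\le\log\sum_y\prod_if_i(y)^{1/(p-1)}\le o(L),
\]
where $y$ runs over the possible values of $Y$. Thus
\[
(p-1)H(Y)\le\sum_i\bigl(H(Y)-H(Y\mid\ell_i)\bigr)+o(L),
\]
which rearranges to the claim.
\end{proof}

\begin{lemma} \label{powers}
If $S$ is a random variable in $[-1,1]$ and $1\le j\le q$, then
\[
L-H([S^j]_L)\le j\bigl(L-H([S]_L)\bigr)+O(\log L).
\]
\end{lemma}

\begin{proof}
Let $b=\min(L,\lfloor-\log|S|\rfloor)$, so that $H(b)=O(\log L)$. We have $H([S]_L\mid b)\le L-\E b+O(1)$. Given $b$, each value of $[S^j]_L$ is compatible with $O(2^{(j-1)b})$ values of $[S]_L$. Therefore
\begin{align*}
H([S^j]_L\mid b)&\ge H([S]_L\mid b)-(j-1)\E b-O(1)\\
&\ge jH([S]_L\mid b)-(j-1)L-O(1).\qedhere
\end{align*}
\end{proof}

\section{Unions of surfaces} \label{surfaces}

Theorem \ref{main} follows from a discretized statement. For a positive integer $X$, let $T_X=T\cap2^{-X}\Z^k$. For $B\subset T_X\times A$, let $B_t=\{w:(t,w)\in B\}$.

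\begin{proposition} \label{discrete}
Let $0<\gamma<\min(p,\alpha-\kappa)$. There are a ball $W$ centered at $w_0$, a cube $T$ centered at $t_0$, and $\epsilon_0>0$ such that the following holds for all large $X$. Suppose that $A\subset W$ is finite and nonempty, and that every ball of radius $\delta\ge2^{-X}$ contains at most $2^{\epsilon_0X}\delta^\alpha|A|$ points of $A$. If $B\subset T_X\times A$ and $|B|\ge2^{-\epsilon_0X}|T_X||A|$, then some $\Phi_t(B_t)$ meets more than $2^{\gamma X}$ dyadic cubes of side $2^{-X}$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main} assuming Proposition \ref{discrete}]
Let $\alpha<\hdim A$ and $0<\gamma_0<\gamma<\min(p,\alpha-\kappa)$. By Frostman's lemma, there is a probability measure $\mu$, compactly supported in $A$, that gives mass $O(\delta^\alpha)$ to balls of radius $\delta$. Take $w_0\in\operatorname{supp}\mu$ and any $t_0$. Let $W,T$ be given by the proposition, and let $W',T'$ be the concentric sets of half the size. Restrict $\mu$ to $W'$ and renormalize.

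Let $E_X$ be the set of $(t,w)\in T'\times\operatorname{supp}\mu$ for which
\[
\mu\{w':|\Phi_t(w')-\Phi_t(w)|\le2^{-X}\}\ge2^{-\gamma_0X}.
\]
Form a finite set $A_X$ by placing $\lceil2^{(N+1)X}\mu(R)\rceil$ points in each dyadic cube $R$ of side $2^{-X}$. For large $X$, this set satisfies the hypothesis of the proposition. Let $B$ consist of those $(t,w)\in T_X\times A_X$ for which $[t]_X\times[w]_X$ meets $E_X$.

Each point of $\Phi_t(B_t)$ is the center of a ball of radius $O(2^{-X})$ whose preimage under $\Phi_t$ has $\mu$-measure at least $2^{-\gamma_0X}$. So $\Phi_t(B_t)$ meets only $O(2^{\gamma_0X})$ cubes, and the proposition forces $B$ to have density below $2^{-\epsilon_0X}$. It follows that $E_X$ has $dt\,d\mu$-measure $O(2^{-\epsilon_0X})$.

By the Borel--Cantelli lemma, for almost every $t\in T'$ the image of $\mu$ under $\Phi_t$ has lower local dimension at least $\gamma_0$ almost everywhere. Hence $\hdim\Phi_t(A)\ge\gamma_0$ for these $t$. Countably many cubes $T'$ cover $\TT$, and \eqref{slicebound} follows on letting $\alpha$ and $\gamma_0$ increase. The slicing inequality \cite[Theorem 7.7]{Mattila} then gives \eqref{unionbound}.
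\end{proof}

The proposition rests on two lemmas. The first says that a large fiber of $\Phi_t$ contains a star. Put
\[
M=2q+2,\qquad K_0=Mq^2\kappa+1,\qquad K=K_0+Mq^2.
\]
Given positive integers $\xi$ and $\Lambda$, define
\[
I_b=[\xi-(b+1)\Lambda,\ \xi-b\Lambda],\qquad 0\le b<K.
\]

\begin{lemma} \label{narrow}
For every $\theta>0$ there is $\eta>0$ such that the following holds, with $W,T$ as in Lemma \ref{local}. Let $\Lambda\ge L$, with $L$ sufficiently large. Let $t\in T$, and let $S\subset W$ be a finite set such that $\Phi_t(S)$ lies in a cube of side $2^{-\xi}$. If $S$ contains no star at $t$ on any $I_b$, then $S$ can be covered by
\[
O\bigl(2^{(\kappa+\theta)\xi+C_1\Lambda}\bigr)
\]
balls of radius $2^{-\xi}$. Here $C_1$ depends only on $N,q,\kappa$.
\end{lemma}

\begin{proof}
Let $\rho$ be a large integer, to be chosen in terms of $\theta$, and take $\eta$ from Lemma \ref{compact}. For $w\in S$ and each $b$, apply that lemma to the shapes of all contacts at $t$ on $I_b$ between $w$ and other points of $S$. We obtain subspaces $U_{j,b}(w)$ such that every shape of order $j$ is within $2^{-\rho}$ of $U_{j,b}(w)$. After splitting $S$ into boundedly many parts, we may assume that $\dim U_{j,b}(w)=\kappa_{j,b}$ does not depend on $w$.

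We have $\sum_j\kappa_{j,b}\le\kappa$ for each $b$, so
\[
\sum_{b=0}^{K_0-1}\sum_{j=1}^q\kappa_{j,b+Mj^2}\le K\kappa<K_0(\kappa+1).
\]
Since the summands are integers, we can fix $b<K_0$ with
\begin{equation} \label{shift}
\sum_{j=1}^q\kappa_{j,b+Mj^2}\le\kappa.
\end{equation}

We will subdivide $S$ according to the precisions
\[
x_i(h)=\xi-b\Lambda-ih+M\Lambda i^2,\qquad 0\le i\le q,
\]
as $h$ decreases to $h_0=(2Mq+3)\Lambda$. The strict convexity in $i$ is what makes one order of contact dominate the others.

\medskip
\noindent\textbf{Claim.} \emph{Let $h\ge h_0$ and $j\ge1$. Suppose that $|\Delta_i|\le2^{-x_i(h)+\Lambda}$ for $0\le i\le q$, and that $y=-\log|\Delta_j|$ satisfies $|y-x_j(h)|\le\Lambda$. Then the pair has contact of order $j$ on $I_{b+Mj^2}$.}
\medskip

To see this, write $z=\xi-(b+Mj^2)\Lambda-z'$ with $0\le z'\le\Lambda$. Then
\[
a=\frac{z-y}j=h-2Mj\Lambda+\omega,\qquad|\omega|\le2\Lambda.
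\]
So $a\ge\Lambda\ge L$. For $i\ne j$,
\[
x_i(h)+ia-z=M\Lambda(i-j)^2+i\omega+z'\ge(M-2q)\Lambda=2\Lambda.
\]
This gives \eqref{contact} and proves the claim.

We maintain integers $n_1,\dots,n_q$ and a partition of $S$ such that $|\Delta_i|\le2^{-n_i}$, $1\le i\le q$, for all pairs in the same part. Begin with the trivial partition and $n_i=x_i(h)$, where $h\in h_0+\rho\mathbb N$ is so large that these numbers are negative. To pass from $h$ to $h-\rho$, we raise each $n_j$ by $\rho$ a total of $j$ times. During this round,
\[
x_i(h)\le n_i\le x_i(h)+q\rho.
\]
The hypothesis on $\Phi_t(S)$ gives $|\Delta_0|\le2^{-x_0(h)+\Lambda}$ throughout.

Consider one step, in which $n_j$ is raised. Fix a point $w$ in a given part. We may assume $\Lambda\ge(q+1)\rho$. If $w'$ lies in the same part and $|\Delta_j|\ge2^{-n_j-\rho}$, the claim applies to $(w,w')$. Thus, for every $w'$ in the part, $\Delta_j$ has norm at most $2^{-n_j}$ and lies within $2^{-n_j-\rho}$ of $U_{j,b+Mj^2}(w)$. The step can therefore be made by splitting each part into at most
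\[
C_0\,2^{\rho\kappa_{j,b+Mj^2}}
\]
pieces, where $C_0$ depends only on $k,m,q$.

No splitting is needed while $n_j+\rho\le0$, and $x_j(h_0)\le\xi$. So for each $j$, at most $\xi/\rho+1$ steps require splitting. By \eqref{shift}, the final number of parts is $O(2^{\kappa\xi}C_0^{q\xi/\rho})$. This is $O(2^{(\kappa+\theta)\xi})$ if $\rho$ is large. At the end, $n_j\ge\xi-O(\Lambda)$ for every $j$. By Lemma \ref{local}(a), each part then has diameter $O(2^{-\xi+O(\Lambda)})$, and the lemma follows.
\end{proof}

The second lemma is the hairbrush argument. In it, and in the rest of this section, $X\to\infty$ along a sequence. We call a subset of $T_X\times A$ \emph{dense} if it has at least $2^{-o(X)}|T_X||A|$ elements. Constants implicit in $O(\cdot)$ may depend on $\eta$. For a random pair $(t,w)$ we write $Z=\Phi_t(w)$.

\begin{lemma} \label{broad}
Let $\Lambda=QL$, where $Q$ is a fixed positive integer and $L\approx X$. Let $I=[z_0,z_0+\Lambda]\subset[0,X-L]$, with $z_0$ an integer. Let $A\subset W$ be finite and $B\subset T_X\times A$ dense. Suppose that each $(t,w)\in B$ is the center of a star at $t$ on $I$, with partners $w_i(t,w)\in A$, and that each map $(t,w)\mapsto(t,w_i(t,w))$ is injective.

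Then there is a dense $B^*\subset B$ such that, for $(t,w)$ uniformly distributed on $B^*$,
\[
H([Z]_{z_0+\Lambda}\mid t)-H([Z]_{z_0}\mid t)\ge p\Lambda-pq^2mL-o(X).
\]
\end{lemma}

\begin{proof}
By pigeonholing, choose a dense $B^*\subset B$ on which, for each $i$, the following do not vary: the order $j_i$, the vector $\sigma_i$, and the integer $y_i=\lfloor-\log|\Delta_{j_i}|\rfloor\in[0,X]$. We also arrange that the direction of $v_i(\sigma_i)$ stays in one cap, small enough for Lemma \ref{entkakeya} to apply. Note that $\eta\lesssim|v_i(\sigma_i)|\lesssim1$.

Fix $z=z_0+\nu L$ with $0\le\nu<Q$. For each $i$ we construct a random line $\ell_i$ passing near $Z$. We work with one $i$ at a time and drop it from the notation.

\medskip
\noindent\textbf{Step 1: the line.}
Write points of $T_X$ as $t=\tau\sigma+(0,t^\perp)$. Both $\tau$ and $t^\perp$ lie on the grid of spacing $2^{-X}$. Put
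\[
a=\lceil(z-y)/j\rceil,\qquad\mathcal S=(t^\perp,[\tau]_a).
\]
Then $0\le a\le X-L$, and $\mathcal S$ specifies a segment through $t$ that is parallel to $\sigma$.

Given $(t,w)$, choose $t'$ uniformly among the points of this segment with $(t',w)\in B^*$. Then $t$ and $t'$ are conditionally independent given $(w,\mathcal S)$, and $(t',w)$ is uniform on $B^*$.

Let $w'$ be the $i$th partner of $(t',w)$. Let $u$ be the vector $2^y\Delta_j(\sigma)$, computed for the pair $(w,w')$ at $t'$ and rounded to the grid $2^{-L}\Z^m$. Then $|u|\approx1$ and $H(u)\le mL+O(1)$. The law of $(t',w',u)$ does not depend on $z$.

With $S=2^a(\tau-\tau')\in[-1,1]$, formula \eqref{hair} gives
\begin{equation} \label{radial}
Z=\Phi_t(w')+2^{-y-ja}S^ju+O(2^{-z-L}),\qquad2^{-y-ja}\approx2^{-z}.
\end{equation}
Set $\ell=\Phi_t(w')+\R u$. This line is a function of $(t,w',u)$, and it passes within $O(2^{-z-L})$ of $Z$.

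\medskip
\noindent\textbf{Step 2: the attachment point is spread out.}
For integers $0\le a'\le X$, define
\[
\psi(a')=a'-H([\tau']_{a'}\mid t'^\perp,w',u).
\]
This function is nondecreasing, it does not depend on $z$, and $\psi(0)\ge-O(1)$. By injectivity, $(t',w')$ is uniform on a dense set, so $H(t'\mid w')\ge kX-o(X)$. Hence
\[
H(\tau'\mid t'^\perp,w',u)\ge H(t'\mid w')-H(u)-H(t'^\perp)\ge X-mL-o(X).
\]
It follows that
\begin{equation} \label{total}
\psi(X)-\psi(0)\le mL+o(X).
\end{equation}
Put $D_z=\psi(a+L)-\psi(a)$. By the chain rule,
\[
H([\tau']_{a+L}\mid\mathcal S,w',u)=L-D_z.
\]

Conditioning also on $t$ costs little. Since $(w',u)$ is a function of $(t',w)$, the loss is at most
\begin{align*}
I(t;t',w\mid\mathcal S)&=I(t;w\mid\mathcal S)\\
&=H(t\mid\mathcal S)+H(\mathcal S\mid w)-H(t\mid w)\le o(X).
\end{align*}
For the last inequality, a segment contains at most $2^{X-a}$ grid points, there are $O(2^{(k-1)X+a})$ segments, and $H(t\mid w)\ge kX-o(X)$. As $t$ determines $\mathcal S$, we conclude that
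\[
H([S]_L\mid t,w',u)\ge L-D_z-o(X).
\]

\medskip
\noindent\textbf{Step 3: the point is spread out along the line.}
By \eqref{radial}, once $(t,w',u)$ is given, $[Z]_z$ takes $O(1)$ values, and $[Z]_{z+L}$ determines $[S^j]_L$ up to $O(1)$ choices. Lemma \ref{powers} now yields
\begin{align*}
H([Z]_{z+L}\mid t,[Z]_z,\ell)&\ge H([S^j]_L\mid t,w',u)-O(1)\\
&\ge L-qD_z-o(X).
\end{align*}

\medskip
\noindent\textbf{Step 4: summing.}
Restore the index $i$, and choose the points $t_i'$ independently given $(t,w)$. Condition on $(t,[Z]_z)$, rescale the cube $[Z]_z$ to unit size, and apply Lemma \ref{entkakeya}. This gives
\[
H([Z]_{z+L}\mid t)-H([Z]_z\mid t)\ge pL-q\sum_{i=1}^pD_{z,i}-o(X).
\]
Increasing $z$ by $j_iL$ increases the corresponding $a$ by exactly $L$. So the increments $D_{z,i}$ telescope within each residue class of $\nu$ modulo $j_i$, and \eqref{total} gives $\sum_zD_{z,i}\le qmL+o(X)$. Summing over the $Q$ values of $z$ proves the lemma.
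\end{proof}

\begin{proof}[Proof of Proposition \ref{discrete}]
Choose $\gamma'$ with $\gamma<\gamma'<\min(p,\alpha-\kappa)$, and put $\theta=(\alpha-\kappa-\gamma')/2$. Take $\eta,W,T$ from Lemma \ref{narrow}.

If the proposition fails, then along a sequence $X\to\infty$ there are sets $A$ and dense sets $B$ such that each $\Phi_t(B_t)$ meets at most $2^{\gamma X}$ cubes of side $2^{-X}$, and each ball of radius $\delta\ge2^{-X}$ contains at most $2^{o(X)}\delta^\alpha|A|$ points of $A$.

\medskip
\noindent\textbf{Making $B$ uniform.}
For integers $0\le z\le X$, let $\mu_z(t,w)$ be the proportion of $w'\in A$ with $[\Phi_t(w')]_z=[\Phi_t(w)]_z$. The pairs with $\mu_X(t,w)<2^{-(m+1)X}$ make up a proportion $O(2^{-X})$ of $T_X\times A$, and we discard them.

Consider $\lfloor\log X\rfloor$ roughly equally spaced levels $z$, including $0$ and $X$. There are only $2^{o(X)}$ possibilities for the list of integers $\lfloor-\log\mu_z(t,w)\rfloor$ at these levels. Replacing $B$ by a dense subset, we may assume that the list is a constant, $(F_X(z))_z$.

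At each chosen level, every $\Phi_t(B_t)$ meets at most $2^{F_X(z)+1}$ cubes, and each of these cubes contains the images of at most $2^{-F_X(z)}|A|$ points. If $(t,w)$ is uniform on any dense subset of $B$, then $H(w\mid t)\ge\log|A|-o(X)$. The two bounds then give $H([Z]_z\mid t)=F_X(z)+o(X)$.

This entropy is nondecreasing and $m$-Lipschitz in $z$. After passing to a subsequence, we therefore obtain a Lipschitz function $F$ on $[0,1]$, with $F(0)=0$ and $F(1)\le\gamma$, such that uniformly in $0\le z\le X$:
\begin{enumerate}[(i)]
\item each $\Phi_t(B_t)$ meets at most $2^{XF(z/X)+o(X)}$ cubes of side $2^{-z}$;
\item $H([Z]_z\mid t)=XF(z/X)+o(X)$ whenever $(t,w)$ is uniform on a dense subset of $B$.
\end{enumerate}

\medskip
\noindent\textbf{Choosing the scale.}
Let $x_0<1$ be the last point at which $F(x_0)\ge\gamma'x_0$. Then $F(1)-F(x_0)<\gamma'(1-x_0)$. So there is a point $x\in(x_0,1)$ at which $F$ is differentiable and
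\[
F(x)<\gamma'x,\qquad F'(x)<\gamma'.
\]
Fix an integer $Q>pq^2m/(p-\gamma')$. Then fix $\epsilon>0$ so small that $K\epsilon<x$, $x+\epsilon<1$, $C_1\epsilon<\theta x/2$, and
\begin{equation} \label{slow}
F(x-b\epsilon)-F(x-(b+1)\epsilon)<\gamma'\epsilon\qquad\text{for }0\le b<K.
\end{equation}
Put $\xi=\lfloor xX\rfloor$, $L=\lfloor\epsilon X/Q\rfloor$ and $\Lambda=QL$.

\medskip
\noindent\textbf{Finding stars.}
For each $t$, repeatedly remove from $B_t$ the points of a star at $t$ on one of the intervals $I_b$, until no star remains. Split what is left according to the value of $[\Phi_t(w)]_\xi$, and apply Lemma \ref{narrow} to each piece. By (i) and the non-concentration of $A$, the number of points left is at most
\[
2^{XF(x)+(\kappa+\theta-\alpha)\xi+C_1\Lambda+o(X)}|A|\le2^{-\theta xX/2+o(X)}|A|.
\]
Since $B$ is dense, at least half of it has been removed. Each star has at most $p+1$ points, so for some $b$ the centers of the removed stars on $I_b$ form a dense set. The stars removed at a given $t$ are disjoint, so the partner maps are injective.

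Lemma \ref{broad} and (ii) now give, in the limit,
\[
F(x-b\epsilon)-F(x-(b+1)\epsilon)\ge\Bigl(p-\frac{pq^2m}Q\Bigr)\epsilon>\gamma'\epsilon.
\]
This contradicts \eqref{slow}.
\end{proof}

\section{Polynomial graphs, spheres, and planes} \label{apps}

It remains to compute $\kappa$ in each case.

\begin{proof}[Proof of Theorem \ref{polythm}]
Dilation invariance gives $V=\bigoplus_{j=0}^qV_j$ with $V_j=V\cap\HH_j$, for some $q\ge1$. By translation invariance, every $P\in V$ takes its values in $V_0$. So we may assume $V_0=\R^m$.

The family $\Phi_t(P)=P(t)$ has type $q$. Indeed, translation by $t$ carries $\ker J^{j-1}_t$ onto $\bigoplus_{i\ge j}V_i$, which also shows that $\g_j=V_j$ at every point. It follows that $D(r)=r+\kappa(r)$.

Let $\varphi$ be the function that equals $r+\beta$ at $D(r)+\beta$ for $0\le\beta\le1$, and equals $r+1$ on $[D(r)+1,D(r+1)]$, for $0\le r<m$. Theorem \ref{main} gives $\hdim\pi_t(A)\ge\varphi(\hdim A)$ for almost every $t$.

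For sharpness, first choose $G$ of dimension $r$ with $\dim V_G=D(r)$, a constant map $e\notin G$, and a compact $C\subset\R$ of dimension $\beta$. Then $A=V_G+Ce$ has dimension $D(r)+\beta$, and $\pi_t(A)=G+Ce$ has dimension $r+\beta$. On the intervals where $\varphi$ is constant, take subsets of $V_{G'}$, where $\dim G'=r+1$ and $\dim V_{G'}=D(r+1)$.

When the dimension is an integer, these examples can be taken to be subspaces, so $f\le\varphi$ at integers. Applying the lower bound to subspaces gives $f\ge\varphi$. Both functions are linear between integers, so $f=\varphi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{spherethm}]
Put $m=n-k$. The manifold of $k$-spheres is covered by countably many charts $\WW$ with the following property: after a rotation, each sphere $w\in\WW$ contains the graph of a smooth map $\phi_w$ over a fixed cube $\TT$. Let $\Phi(w,t)=\phi_w(t)$.

A sphere through a given point is determined by its tangent plane and its mean curvature vector there. Its second fundamental form is the product of that vector with the first fundamental form. In graph coordinates this says that
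\[
D^2\phi_w(t)(s,s)=\bigl(|s|^2+|D\phi_w(t)s|^2\bigr)\,\nu
\]
for some $\nu\in\R^m\setminus\{0\}$, and that $(\phi_w(t),D\phi_w(t),\nu)$ are local coordinates for $w$.

Hence $\Phi$ has type $2$, with $\g_1=\HH_1$ and with $\g_2$ equal to one scalar quadratic form times $\R^m$. So $\kappa(r)=kr+r$. Apply \eqref{unionbound} with $r=d-k$ in each chart, and take the supremum over the charts.
\end{proof}

\begin{proof}[Proof of Theorem \ref{shadowthm}]
After permuting coordinates and passing to a subcollection of the same dimension, we may assume that every member of $\LL$ is a graph
\[
y=M_1\binom1{x'}+M_2x'',\qquad(x',x'',y)\in\R^{k'}\times\R^{k-k'}\times\R^{n-k}.
\]
For each $(k-k')\times(k'+1)$ matrix $t$, this plane contains the $k'$-plane
\[
x''=t\binom1{x'},\qquad y=(M_1+M_2t)\binom1{x'}.
\]
The pair $(t,M_1+M_2t)$ is a system of coordinates on an open set of $k'$-planes. So the set to be estimated contains the union of the surfaces $\Gamma_w$ for
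\[
w=(M_1,M_2),\qquad\Phi_t(w)=M_1+M_2t.
\]
This family has type $1$. Its parameter $t$ has dimension $(k-k')(k'+1)$, and $m=(n-k)(k'+1)$.

For a space $G$ of matrices, let $G_0$ be the space of $u\in\R^{n-k}$ with $u\otimes\R^{k'+1}\subset G$. The map $t\mapsto M_2t$ takes values in $G$ exactly when the range of $M_2$ lies in $G_0$. Since $(k'+1)\dim G_0\le\dim G$,
\[
\kappa(r)\le(k-k')\Bigl\lfloor\frac r{k'+1}\Bigr\rfloor.
\]
Take $r=(k'+1)(d-k+1)-1<m$, so that $\kappa(r)\le(k-k')(d-k)$. Since $\beta\le k'+1$, the right side of \eqref{unionbound} is at least
\[
(k-k')(k'+1)+(k'+1)(d-k)+\beta=(k'+1)(d-k')+\beta.\qedhere
\]
\end{proof}

\end{document}
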